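\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ad}{ad}
\newcommand{\la}{\lambda}
\newcommand{\Th}{\Theta}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\gq}{\ge_Q}

\begin{document}

\title[Folded fermions and Schur $Q$-positivity]{Folded fermions, link patterns and the Schur $Q$-positivity conjectures of Lam and Pylyavskyy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schur $Q$-functions form the bosonic side of the boson-fermion correspondence of type B. In 2008 Lam and Pylyavskyy conjectured that certain quadratic expressions in these functions are Schur $Q$-positive. We prove their cell transfer conjecture for all pairs of skew shifted shapes, their sorting conjecture, and their conjecture on Temperley--Lieb pfaffinants for the $Q$-Jacobi--Trudi matrices of non-skew shapes. We fold a charged fermion along $z\mapsto -z$ into two neutral fermions. The expectation values on the two sides, which are determinants and products of Pfaffians, turn out to be sums of the same functions, indexed by link patterns. We show that these functions are Schur $Q$-positive by realizing them in modules over the affine Sergeev superalgebra. Comparing the two sides also gives a log-concavity theorem for interlacing shapes.
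\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The skew Schur functions are expectation values of a charged fermion, and the skew Schur $Q$-functions are expectation values of a neutral fermion of type B \cite{DJKM,You}. The former are therefore determinants and the latter Pfaffians. Both families satisfy quadratic identities. The Schur functions are also known to satisfy quadratic \emph{inequalities}. Write $\vee$ and $\wedge$ for the union and intersection of diagrams. Lam, Postnikov and Pylyavskyy \cite{LPP} proved that
\[
s_{(\la\vee\nu)/(\mu\vee\rho)}\,s_{(\la\wedge\nu)/(\mu\wedge\rho)}-s_{\la/\mu}\,s_{\nu/\rho}
\]
is Schur positive. From this cell transfer theorem they deduced, among other results, conjectures of Okounkov \cite{Ok} and of Fomin, Fulton, Li and Poon \cite{FFLP}. Their proof combines the Temperley--Lieb immanants of Rhoades and Skandera \cite{RS} with a theorem of Haiman \cite{Ha} that rests on Kazhdan--Lusztig theory. A second proof of the positivity of these immanants, by crystals, is due to Nguyen and Pylyavskyy \cite{NP}.

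Lam and Pylyavskyy \cite{LP} asked for the same theory in type B. They introduced Temperley--Lieb pfaffinants and conjectured the Schur $Q$-positivity of three kinds of expressions: cell transfer differences of skew $Q$-functions, differences obtained by sorting the parts of two strict partitions, and pfaffinants of $Q$-Jacobi--Trudi matrices. For cell transfer they had positivity in monomials and in peak quasisymmetric functions \cite{LPmon,LPpeak,LP}. As far as we know, the three conjectures have remained open. Shifted analogues of positivity theorems cannot be taken for granted: the one for Kostka polynomials was recently disproved \cite{Neg}.

Two questions guide this paper. Do all products of two skew $Q$-functions break into common Schur $Q$-positive pieces? If so, do the same pieces control the determinants that come from the charged fermion? We answer both questions affirmatively, and deduce the conjectures. The third must be restricted to non-skew shapes, for the reason given in Remark \ref{rem:skew}.

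A related construction appears in the treatment of boson-fermion correspondences by Anguelova \cite{An}. There a field at $-z$ is admitted alongside the field at $z$. Combining these two sheets passes between neutral and charged fermions and produces the twisted Heisenberg field. Evaluating an expectation value on both sides then yields a Pfaffian identity. We use this two-sided comparison for the second question, with a similar folding going back to \cite{DJKM}. For the first, a product of two $Q$-functions is a single expectation value in the Fock space of two neutral fermions. In this space no site carries more than two excitations. That bound leads to a calculus of planar pictures, and it is also what forces the pieces to be positive.

\subsection{Overview of the paper}

Section \ref{sec:back} fixes notation and states the known results we use. In Section \ref{sec:main} we define the functions $Q_\Th$, and state the main theorem and its corollaries. The proofs come afterwards. Section \ref{sec:vev} expands the neutral and the charged expectation values along link patterns. It also shows that a pattern for skew shapes can be bent into a pattern for non-skew shapes. Section \ref{sec:pos} proves positivity, and Section \ref{sec:cor} derives the corollaries.

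Several ingredients have predecessors. Our link patterns are the symmetric Temperley--Lieb diagrams of \cite{LP}. Counting orientations of pictures follows \cite{RS,LP}, and the comparison of two sign sequences is modelled on \cite{LPP}. The source of positivity is the theory of Brundan and Kleshchev \cite{BK}, used through the property now called perfectness of a basis \cite{BeK}. Related level two decompositions in type A are found in \cite{BS,Gu}. The new steps are the positivity of the pattern functions in type B, the reduction of skew shapes to non-skew ones at the level of modules, and the comparison with the charged side.

\section{Notation and background}\label{sec:back}

\subsection{Notation}

We identify a strict partition $\la$ with its set of parts. Its length is $\ell(\la)$, and its \emph{height function} is
\[
h_\la(s)=\#\{j:\la_j\ge s\},\qquad s\ge1 .
\]
The strict partitions $\la\vee\nu$ and $\la\wedge\nu$ have parts $\max(\la_j,\nu_j)$ and $\min(\la_j,\nu_j)$. Their height functions are $\max(h_\la,h_\nu)$ and $\min(h_\la,h_\nu)$. The relation $\mu\subseteq\la$ means inclusion of diagrams, that is, $h_\mu\le h_\la$. By $\la\pm1$ we mean the sequence with $\pm1$ added to every part.

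The functions $P_\la$, $Q_\la=2^{\ell(\la)}P_\la$, $Q_{\la/\mu}$ and $q_k=Q_{(k)}$, in variables $y_1,y_2,\dots$, are those of \cite[III.8]{Mac}. We have $Q_{\la/\mu}=0$ unless $\mu\subseteq\la$. For an ordinary partition $\kappa$ put $S_\kappa=\det(q_{\kappa_a-a+b})$. Then $S_\kappa=S_{\kappa'}$, because the $q_k$ involve only odd power sums. Frobenius notation is $(\,\cdot\,|\,\cdot\,)$.

We write $A\gq B$ if $A-B$ is a nonnegative linear combination of the $Q_\la$. Products of such combinations are again such combinations \cite{St}.

A \emph{word} is a finite sequence of letters $0,1,2,\dots$. A \emph{word function} is a finitely supported real function on words. The shuffle product of word functions is
\[
(g*g')(w)=\sum_J g(w_J)\,g'(w_{J^c}),
\]
where $J$ runs over all sets of positions in $w$.

\subsection{The boson-fermion correspondence of type B}

The neutral fermion $\phi(z)=\sum\phi_nz^n$ satisfies $[\phi_m,\phi_n]_+=2(-1)^m\delta_{m,-n}$, and $\phi_n|0\rangle=0$ for $n<0$. For a strict partition of length $\ell$ put
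\[
|\la\rangle=2^{-\ell}\phi_{\la_1}\cdots\phi_{\la_\ell}\phi_0^{\ell}|0\rangle ,
\]
and let $\langle\la|$ be the dual basis.

The elements $\phi_a\phi_b$ with $a>|b|$ span the nilpotent Lie algebra $\mathfrak n$ of type $B_\infty$. It is generated by
\[
F_i=\tfrac12(-1)^i\phi_{i+1}\phi_{-i},\qquad i\ge0,
\]
subject to the Serre relations. These are $[F_i,F_j]=0$ for $|i-j|>1$, $(\ad F_i)^2F_{i\pm1}=0$ for $i\ge1$, and $(\ad F_0)^3F_1=0$. The operator $F_0$ adds a part $1$ to $\la$, and for $i\ge1$ the operator $F_i$ replaces a part $i$ by $i+1$. The coefficient is $1$, and the result is zero if the operation does not give a strict partition.

For $w=i_1\cdots i_n$ put $F_w=F_{i_n}\cdots F_{i_1}$. Let $\mathcal A$ be the space of word functions of the form $w\mapsto g(F_w)$, with $g$ a linear form on $U(\mathfrak n)$. The product $*$ on $\mathcal A$ is dual to the coproduct of $U(\mathfrak n)$. The function
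\[
t_{\la/\mu}(w)=\langle\la|F_w|\mu\rangle
\]
belongs to $\mathcal A$. It is the indicator function of the content words of the standard shifted tableaux of shape $\la/\mu$. We abbreviate $t_\la=t_{\la/\varnothing}$.

The creation modes of the twisted Heisenberg field $\frac14{:}\phi(z)\phi(-z){:}$ are
\[
H_k=\tfrac12\sum_{n>-k/2}(-1)^n\phi_{n+k}\phi_{-n},\qquad k=1,3,5,\dots .
\]
The correspondence of type B \cite{DJKM,You} sends $|\la\rangle$ to $P_\la$ and turns $H_k$ into multiplication by the $k$th power sum. Define the grouplike element
\[
\Gamma=\exp\Big(\sum_{k\ \mathrm{odd}}\frac{2p_k(y)}{k}H_k\Big)
\]
of the completion of $U(\mathfrak n)$. For $g\in\mathcal A$ the value $g(\Gamma)$ is a finite sum. The Cauchy identity for $P$ and $Q$, and the fact that $\Gamma$ is grouplike, give
\begin{equation}\label{eq:vev}
t_{\la/\mu}(\Gamma)=Q_{\la/\mu},\qquad (g*g')(\Gamma)=g(\Gamma)\,g'(\Gamma).
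\end{equation}

\subsection{Folding a charged fermion}

Let $\psi(z)=\sum\psi_nz^n$ and $\psi^*(z)=\sum\psi_n^*z^{-n}$ be charged fermions, with $[\psi_m,\psi_n^*]_+=\delta_{mn}$. In the vacuum the negative positions are filled. The two fields
\[
\phi(z)=\psi(z)+\psi^*(-z),\qquad \hat\phi(z)=\sqrt{-1}\,\big(\psi(z)-\psi^*(-z)\big)
\]
are neutral fermions of type B which anticommute with each other. The sum of the two resulting actions of $\mathfrak n$ is
\begin{equation}\label{eq:charged}
F_i=\psi_{i+1}\psi_i^*+\psi_{-i}\psi^*_{-i-1},\qquad H_k=\sum_n\psi_{n+k}\psi^*_n .
\end{equation}

There are now two natural families of vectors. The \emph{neutral} vectors $|\la,\nu\rangle$ are made by creating $\la$ with $\phi$ and $\nu$ with $\hat\phi$. They span the tensor square of the neutral representation, so that
\[
\langle\la,\nu|F_w|\mu,\rho\rangle=(t_{\la/\mu}*t_{\nu/\rho})(w).
\]
The \emph{charged} vectors are the usual wedge monomials. If $\ell(\la)=\ell(\nu)$, let $|\la,\nu\rangle_c$ have particles at the positions $\la_j$, holes at the positions $-\nu_j$, and position $0$ empty. It corresponds to the partition $(\la\,|\,\nu-1)$. The correspondence of type A gives
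\begin{equation}\label{eq:det}
{}_c\langle\la,\nu|\Gamma|0\rangle=S_{(\la\,|\,\nu-1)} .
\end{equation}

\subsection{The affine Sergeev superalgebra}

Let $\mathcal X_n$ be the affine Sergeev superalgebra over $\mathbb C$, with polynomial generators $x_1,\dots,x_n$ \cite[Part II]{Kl}. It contains the Sergeev superalgebra $\mathcal Y_n$, generated by the symmetric group and a Clifford algebra.

By an $\mathcal X_n$-module we mean a finite-dimensional supermodule in which all eigenvalues of the $x_a^2$ have the form $i(i+1)$, $i\in\mathbb Z_{\ge0}$. We do not distinguish a module from its parity shift. For $w=i_1\cdots i_m$ with $m\le n$, let $M[w]$ be the simultaneous generalized eigenspace of $x_1^2,\dots,x_m^2$ with eigenvalues $i_a(i_a+1)$. It is an $\mathcal X_{n-m}$-module through the remaining generators. The \emph{character} of $M$ is the word function
\[
\ch M(w)=2^{-n}\dim M[w]
\]
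on words of length $n$. For a word function $g\neq0$, let $\varepsilon_i(g)$ be the largest $k$ such that some word in the support of $g$ ends in $i^k$.

We use the following published facts. For (S1)--(S3) see \cite{BK} and \cite[Part II]{Kl}, where characteristic zero is the case of type $B_\infty$. For (S4) see \cite{Na,Kl}, and for (S5) see \cite{Se,Jo,WW}.

\begin{enumerate}
\item[(S1)] Characters satisfy the Serre relations, that is, $\ch M\in\mathcal A$. The module induced from the outer tensor product $M\boxtimes N$ has character $\ch M*\ch N$.
\item[(S2)] The irreducible characters are linearly independent. The words in the support of an irreducible character are rearrangements of one another.
\item[(S3)] Let $T$ be an irreducible character with $\varepsilon_i(T)=k\ge1$. Then $w\mapsto T(wi^k)$ is a positive multiple of an irreducible character $T'$. For fixed $i$ and $k$ the map $T\mapsto T'$ is injective.
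\item[(S4)] The irreducible $\mathcal Y_n$-modules $D^\la$ are indexed by the strict partitions of $n$. They become $\mathcal X_n$-modules when the $x_a$ act by the Jucys--Murphy elements, and $\ch D^\la$ is a positive multiple of $t_\la$.
\item[(S5)] The additive map $\Fr$ on $\mathcal Y_n$-modules with $\Fr D^\la=2^{-\lfloor\ell(\la)/2\rfloor}Q_\la$ turns induction of outer tensor products into multiplication, and restriction into the coproduct. The coefficient of $y_1\cdots y_n$ in $\Fr M$ is $\dim M$.
\end{enumerate}

\section{Link pattern functions: definition, overview, examples}\label{sec:main}

\subsection{Definition and main theorem}

\begin{defn}[\textbf{Occupations and link patterns}]
An \emph{occupation} is a finitely supported sequence $\bb=(b_1,b_2,\dots)$ with entries in $\{0,1,2\}$. The site $s$ is \emph{single} if $b_s=1$. The occupation of a pair of strict partitions records how many of the two have the part $s$.

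Fix a bottom occupation $\ba$ and a top occupation $\bb$. Their \emph{points} are the single sites of $\bb$ in increasing order, followed by the single sites of $\ba$ in decreasing order. A \emph{link pattern} $\Th$ is a noncrossing partial matching of the points such that no unmatched point lies between the ends of an arc. The number of unmatched points is $u(\Th)$. We regard $\ba$ and $\bb$ as part of $\Th$.
\end{defn}

\begin{defn}[\textbf{Signs}]
Suppose that $(\mu,\rho)$ has occupation $\ba$ and $(\la,\nu)$ has occupation $\bb$. A top point has sign $+$ if it is a part of $\la$, and $-$ if it is a part of $\nu$. A bottom point has sign $-$ if it is a part of $\mu$, and $+$ if it is a part of $\rho$. This is a bijection between such quadruples and all sign sequences $\sigma$ on the points. We call $\Th$ \emph{compatible} with $\sigma$, and write $\Th\sim\sigma$, if every arc joins opposite signs.
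\end{defn}

\begin{defn}[\textbf{The picture of a word}]\label{def:pic}
The letter $0$ raises the occupation of site $1$ by one. A letter $i\ge1$ transfers one unit from site $i$ to site $i+1$. A word is \emph{admissible from $\ba$ to $\bb$} if its letters, applied in order, take $\ba$ to $\bb$ through occupations.

To draw such a word, let time run upwards and put a vertical wall to the left of site $1$. Draw a vertical strand wherever a site is single. Each letter contributes one of the following pieces, according to its effect on the sites $(i,i+1)$, or on site $1$ when $i=0$:
\[
\begin{array}{ll}
(1,0)\to(0,1)\text{ or }(2,1)\to(1,2): &\text{the strand moves to the other site},\\
(2,0)\to(1,1): &\text{a cup creates two strands},\\
(1,1)\to(0,2): &\text{a cap joins two strands},\\
0\to1\text{ or }1\to2: &\text{the strand at site $1$ starts or ends on the wall}.
\end{array}
\]
The picture is planar, so it determines a link pattern $\Th(w)$. The unmatched points are those connected to the wall. Let $c(w)$ be the number of components containing no top or bottom point. These are the closed loops and the curves from wall to wall.
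\end{defn}

\begin{defn}[\textbf{Link pattern functions}]
Put $g_\Th(w)=2^{c(w)}$ if $w$ is admissible from $\ba$ to $\bb$ and $\Th(w)=\Th$, and $g_\Th(w)=0$ otherwise. By Lemma \ref{lem:span} below, $g_\Th\in\mathcal A$. Define
\[
Q_\Th=g_\Th(\Gamma).
\]
\end{defn}

\begin{thm}\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(i)] \textup{\textbf{(Neutral side)}} For strict partitions $\la,\mu,\nu,\rho$ with sign sequence $\sigma$,
\[
Q_{\la/\mu}\,Q_{\nu/\rho}=\sum_{\Th\sim\sigma}Q_\Th .
\]
\item[(ii)] \textup{\textbf{(Charged side)}} If $\mu=\rho=\varnothing$ and $\ell(\la)=\ell(\nu)=\ell$, then
\[
2^\ell S_{(\la\,|\,\nu-1)}=\sum_\Th 2^{u(\Th)/2}Q_\Th .
\]
Here the sum is over those $\Th\sim\sigma$ whose unmatched points, read from right to left, have signs $-,+,-,+,\dots$.
\item[(iii)] \textup{\textbf{(Positivity)}} $Q_\Th\gq0$ for every link pattern $\Th$.
\end{enumerate}
\end{thm}

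\begin{example}
Let $\ba=0$ and $\bb=(1,1,1,0,\dots)$. There are three patterns: the one without arcs, the arc $12$, and the arc $23$. Their functions are $Q_{321}$, $2Q_{42}$ and $2Q_{51}+2Q_{42}$. The product $Q_3Q_{21}$ has signs $(-,-,+)$ and is the sum of the first and the third. The product $Q_{31}Q_2$ has signs $(+,-,+)$ and is the sum of all three.
\end{example}

\subsection{The conjectures of Lam and Pylyavskyy}

\begin{cor}[\textbf{Cell transfer}]\label{cor:cell}
For any two skew shifted shapes $\la/\mu$ and $\nu/\rho$,
\[
Q_{(\la\vee\nu)/(\mu\vee\rho)}\,Q_{(\la\wedge\nu)/(\mu\wedge\rho)}\gq Q_{\la/\mu}\,Q_{\nu/\rho}.
\]
\end{cor}

\begin{cor}[\textbf{Sorting}]\label{cor:sort}
Let $\la^1/\mu^1,\dots,\la^k/\mu^k$ be skew shifted shapes. Let $\gamma$ list all parts of the $\la^j$, and $\delta$ all parts of the $\mu^j$, in weakly decreasing order. Put $\gamma^{[j]}=(\gamma_j,\gamma_{j+k},\gamma_{j+2k},\dots)$, and define $\delta^{[j]}$ likewise. Then
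\[
\prod_{j=1}^kQ_{\gamma^{[j]}/\delta^{[j]}}\gq\prod_{j=1}^kQ_{\la^j/\mu^j}.
\]
\end{cor}

The sorting conjecture of \cite{LP} is the case of two non-skew shapes.

For the third conjecture, let $\gamma_1\ge\dots\ge\gamma_{2n}\ge0$ with $\gamma_{2n-1}>0$. Let $A$ be the skew-symmetric matrix with entries $Q_{(\gamma_a,\gamma_b)}$ for $a<b$, where $Q_{(r,r)}=0$ and $Q_{(r,0)}=q_r$. For $I\subseteq\{1,\dots,2n\}$ of even size, let $A_I$ be the principal submatrix. We also view $I$ as the sign sequence which is $+$ exactly on $I$.

\begin{cor}[\textbf{Pfaffinants}]\label{cor:pf}
Let $c_I$, for $|I|$ even, be real numbers such that
\begin{equation}\label{eq:crit}
\sum_{I:\ D\sim I}c_I\ge0\quad\text{for every link pattern $D$ on }\{1,\dots,2n\}.
\end{equation}
Then $\sum_Ic_I\Pf A_I\,\Pf A_{I^c}\gq0$.
\end{cor}

Condition \eqref{eq:crit} is the criterion of \cite{LP} for positivity on planar networks. By the decomposition of complementary Pfaffians proved there, the Temperley--Lieb pfaffinants satisfy it. Corollary \ref{cor:pf} therefore proves their Schur $Q$-positivity on these matrices.

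\begin{remark}\label{rem:skew}
Corollary \ref{cor:pf} does not extend verbatim to the matrices of J\'ozefiak and Pragacz \cite{JP} for skew shapes. The expression $a_{13}a_{24}-a_{14}a_{23}$ satisfies \eqref{eq:crit}. If $\la$ and $\mu$ have two parts each, then $a_{34}=0$ in their matrix, and this expression equals $-Q_{\la/\mu}$. For skew shapes the signs of the inner parts have to be reversed, and Theorem \ref{thm:main} is the resulting statement.
\end{remark}

\subsection{Determinants and products of Pfaffians}

The classical identity $Q_\la^2=2^{\ell(\la)}S_{(\la\,|\,\la-1)}$ is the common case of the first two inequalities below.

\begin{cor}\label{cor:det}
Let $\la$ and $\nu$ be strict partitions of the same length $\ell$.
\begin{enumerate}
\item[(a)] If $\nu\subseteq\la$, then $Q_\la Q_\nu\gq2^\ell S_{(\la\,|\,\nu-1)}$.
\item[(b)] If $\nu_1\ge\la_1\ge\nu_2\ge\dots\ge\la_\ell$, then $2^\ell S_{(\la\,|\,\nu-1)}\gq Q_\la Q_\nu$.
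\item[(c)] \textup{\textbf{(Log-concavity)}} If $\la_1\ge\nu_1\ge\la_2\ge\dots\ge\nu_\ell$ and $\la_j\ge\nu_j+2$ for all $j\le\ell$, then $Q_{\la-1}Q_{\nu+1}\gq Q_\la Q_\nu$.
\end{enumerate}
\end{cor}

\section{Expectation values and link patterns}\label{sec:vev}

\subsection{The neutral side}

\begin{lem}\label{lem:neutral}
$t_{\la/\mu}*t_{\nu/\rho}=\sum_{\Th\sim\sigma}g_\Th$.
\end{lem}

\begin{proof}
The value of the left side at $w$ counts the ways to pass from $(\mu,\rho)$ to $(\la,\nu)$ by letting each letter act on one of the two partitions. There are none unless $w$ is admissible from $\ba$ to $\bb$. If it is, a way of passing is determined by which partition owns each single site at each time. Orient a strand upwards when it belongs to the first partition, and downwards otherwise.

We compare with the list in Definition \ref{def:pic}. A moving strand keeps its owner. The two strands of a cup have different owners, in either order. The same holds for a cap, since a part $i$ cannot be raised in a partition that already has the part $i+1$. A strand that starts or ends on the wall may have either owner.

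Hence the ways of passing are exactly the orientations of the picture which leave it at the points with sign $+$ and enter it at the points with sign $-$. Such orientations exist if and only if $\Th(w)\sim\sigma$, and then there are $2^{c(w)}$ of them.
\end{proof}

\begin{lem}\label{lem:span}
Each $g_\Th$ is a linear combination of the products $t_{\la/\mu}*t_{\nu/\rho}$ with the same occupations. In particular $g_\Th\in\mathcal A$.
\end{lem}

\begin{proof}
Order sign sequences lexicographically, with $+>-$. The largest sequence compatible with $\Th$ has $-$ at the later end of each arc and $+$ elsewhere. It determines $\Th$: match each $-$, in order, with the nearest preceding $+$ not yet used. So the indicator functions of the sets $\{\sigma:\Th\sim\sigma\}$ are linearly independent. The equations of Lemma \ref{lem:neutral} can therefore be solved for the $g_\Th$.
\end{proof}

Evaluating Lemma \ref{lem:neutral} at $\Gamma$ and using \eqref{eq:vev} proves Theorem \ref{thm:main}(i).

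\subsection{The charged side}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
We compute ${}_c\langle\la,\nu|F_w|0\rangle$ from \eqref{eq:charged}. Regard the particles at positive positions as a first strict partition, and the holes at negative positions as a second one. The letters $i\ge1$ then act as in the proof of Lemma \ref{lem:neutral}.

The letter $0$ acts differently. If position $0$ is empty, it fills this position and adds a part $1$ to the second partition. If position $0$ is filled, it empties this position and adds a part $1$ to the first partition.

In both wall pieces of Definition \ref{def:pic}, adding a part to the first partition gives a strand oriented away from the wall. Adding a part to the second gives a strand oriented towards the wall. So we must count the orientations of Lemma \ref{lem:neutral} whose $2\ell$ ends on the wall, read from below, point alternately towards and away from the wall.

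A curve from wall to wall encloses an even number of other ends on the wall. It therefore has exactly one permitted orientation, and deleting all such curves preserves the alternation. The remaining ends, read from below, lead to the unmatched points read from right to left. Their signs must be $-,+,-,+,\dots$.

When this holds and $\Th(w)\sim\sigma$, only the closed loops can be oriented freely. There are $\ell-u(\Th)/2$ curves from wall to wall, so the count is $2^{c(w)-\ell+u(\Th)/2}$. Evaluating the resulting identity of word functions at $\Gamma$ and using \eqref{eq:det} completes the proof.
\end{proof}

\subsection{Bending the bottom points to the top}

\begin{lem}\label{lem:real}
Every link pattern with $\ba=0$ is $\Th(w)$ for some admissible word $w$.
\end{lem}

\begin{proof}
We use induction on $\sum_s sb_s$, the case $\bb=0$ being trivial. In each case below we name a smaller occupation and a final piece of the word.

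If $(b_i,b_{i+1})$ is $(0,1)$ or $(1,2)$ for some $i$, replace it by $(1,0)$ or $(2,1)$ respectively, and end with the letter $i$. If it is $(0,2)$, replace it by $(2,0)$ and end with $ii$. If $b_1=2$, replace it by $0$ and end with $00$. None of these endings changes the pattern.

Otherwise $\bb=(1,\dots,1,0,\dots)$. If the pattern has an arc, an innermost arc joins two sites $i$ and $i+1$. Delete it, replace $(1,1)$ by $(2,0)$, and end with $i$. If there is no arc, replace $b_1$ by $0$ and end with $0$.
\end{proof}

\begin{lem}[\textbf{Bending}]\label{lem:bend}
For every link pattern $\Th$ there are a link pattern $\widehat\Th$ with bottom occupation $0$ and a word $v$ such that
\[
g_\Th(w)=2^{-c(v)}\,g_{\widehat\Th}(vw)\qquad\text{for all words }w .
\]
\end{lem}

\begin{proof}
Choose $N$ with $a_s=b_s=0$ for $s>N$. Let $s_1>\dots>s_r$ be the single sites of $\ba$. Form $\hat\ba$ and $\hat\bb$ from $\ba$ and $\bb$ by making the sites $N+1,\dots,N+r$ single. By Lemma \ref{lem:real} there is a word $v$, admissible from $0$ to $\hat\ba$, whose pattern consists of the nested arcs joining $s_j$ to $N+j$.

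Identify the bottom point $s_j$ with the top point $N+j$. This preserves the order of the points, and turns $\Th$ into a pattern $\widehat\Th$ for the occupations $0$ and $\hat\bb$.

A word from $\ba$ to $\bb$, or from $\hat\ba$ to $\hat\bb$, contains the letter $i$ exactly $\sum_{s>i}(b_s-a_s)$ times. It thus contains no letter $i\ge N$. Hence $vw$ is admissible from $0$ to $\hat\bb$ if and only if $w$ is admissible from $\ba$ to $\bb$.

In that case the picture of $v$ prolongs the strand of $w$ at the bottom point $s_j$ to the top point $N+j$. So $\Th(vw)=\widehat\Th$ if and only if $\Th(w)=\Th$, and $c(vw)=c(v)+c(w)$.
\end{proof}

\section{Positivity of the link pattern functions}\label{sec:pos}

Let $\mathcal C$ be the cone of nonnegative real combinations of irreducible characters. It contains the character of every module. Since
\begin{equation}\label{eq:left}
\ch(M[v])(w)=2^{|v|}\ch M(vw),
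\end{equation}
where $|v|$ is the length of $v$, the cone is stable under the operation $g\mapsto(w\mapsto g(vw))$.

\subsection{Non-skew shapes}

Fix a top occupation $\bb$. Let $\mathcal S(\bb)$ be the set of irreducible characters supported on words that are admissible from $0$ to $\bb$. For each letter $i$ define
\[
k_i=\begin{cases}
2&\text{if $i\ge1$ and }(b_i,b_{i+1})=(0,2),\ \text{ or if $i=0$ and }b_1=2,\\
1&\text{otherwise.}
\end{cases}
\]

\begin{lem}\label{lem:string}
If $T\in\mathcal S(\bb)$, then $\varepsilon_i(T)\in\{0,k_i\}$ for every $i$.
\end{lem}

\begin{proof}
Occupations lie between $0$ and $2$, so an admissible word ends in at most $k_i$ letters $i$. It remains to show that $\varepsilon_i(T)=2$ when $k_i=2$.

Choose $N\ge2$ larger than all letters that occur. The generators $F_0,\dots,F_{N-1}$ generate a maximal nilpotent subalgebra $\mathfrak n_N$ of $\mathfrak{so}_{2N+1}$. Let $\Lambda_0$ be the spin weight. By (S1), $T$ is a linear form on $U(\mathfrak n_N)$. No word admissible from $0$ begins with a letter $j\ge1$ or with $000$. Hence $T$ factors through
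\[
U(\mathfrak n_N)\Big/\Big(U(\mathfrak n_N)F_0^3+\sum_{j=1}^{N-1}U(\mathfrak n_N)F_j\Big).
\]
This quotient is the finite-dimensional irreducible module $V$ of highest weight $2\Lambda_0$ \cite[\S21.4]{Hu}.

The form $T$ is nonzero on the weight space $V_\omega$ reached by the words from $0$ to $\bb$. The value of $\omega$ on the $i$th simple coroot is $b_i-b_{i+1}$ for $i\ge1$, and $2-2b_1$ for $i=0$. If $k_i=2$, this value is $-2$. By the representation theory of $\mathfrak{sl}_2$, the operator $F_i^2$ then maps $V_{\omega+2\alpha_i}$ onto $V_\omega$. So $T$ is nonzero on a word ending in $ii$.
\end{proof}

\begin{prop}\label{prop:straight}
If $\Th$ has bottom occupation $0$, then $g_\Th\in\mathcal C$.
\end{prop}

\begin{proof}
We use induction on the length $n=\sum_s sb_s$ of the admissible words. The case $n=0$ is trivial, so let $n>0$.

Let $(\la,\nu)$ have occupation $\bb$. By (S1) and (S4), $t_\la*t_\nu$ is a positive multiple of the character of a module. It is supported on words admissible from $0$ to $\bb$. Characters have nonnegative values, so all composition factors of this module have characters in $\mathcal S(\bb)$. By Lemma \ref{lem:span} we can therefore write
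\[
g_\Th=\sum_{T\in\mathcal S(\bb)}m_T\,T,\qquad m_T\in\mathbb R .
\]

Fix $T_0\in\mathcal S(\bb)$. Let $i$ be the last letter of some word in its support, and put $k=k_i$. By Lemma \ref{lem:string}, $\varepsilon_i(T_0)=k$, and every other $T$ has $\varepsilon_i(T)$ equal to $0$ or $k$. Hence (S3) gives
\begin{equation}\label{eq:strip}
g_\Th(wi^k)=\sum_{T:\ \varepsilon_i(T)=k}m_T\,d_T\,T'(w),
\end{equation}
where $d_T>0$ and the $T'$ are pairwise distinct irreducible characters.

On the other hand, the picture of $wi^k$ is obtained by adding fixed pieces on top of the picture of $w$. So $\Th(wi^k)$ and $c(wi^k)-c(w)$ depend only on $\Th(w)$. The left side of \eqref{eq:strip} is thus a nonnegative combination of functions $g_{\Th'}$ on shorter words. It lies in $\mathcal C$ by induction. Linear independence (S2) now gives $m_{T_0}\ge0$.
\end{proof}

\subsection{Skew shapes}

Lemma \ref{lem:bend}, Proposition \ref{prop:straight} and \eqref{eq:left} together give the following.

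\begin{prop}\label{prop:cone}
$g_\Th\in\mathcal C$ for every link pattern $\Th$. \qed
\end{prop}

It remains to compare the expectation value $g(\Gamma)$ with the map $\Fr$. By (S2) there is a linear map $\Phi$ on the span of the characters such that $\Phi(\ch M)$ is the image under $\Fr$ of the restriction of $M$ to $\mathcal Y_n$. Clearly $\Phi(g)\gq0$ for $g\in\mathcal C$. The map $\Phi$ is multiplicative by (S1) and (S5), because restriction from $\mathcal X$ to $\mathcal Y$ commutes with induction of outer tensor products.

\begin{lem}\label{lem:frob}
The function $t_{\la/\mu}$ lies in $\mathcal C$, and $\Phi(t_{\la/\mu})=Q_{\la/\mu}$.
\end{lem}

\begin{proof}
We may assume $\mu\subseteq\la$. Put $m=|\mu|$ and $n=|\la|-m$, and let $v$ be the content word of a standard shifted tableau of shape $\mu$. By (S4) and \eqref{eq:left}, the character of $D^\la[v]$ is a positive multiple of $t_{\la/\mu}$.

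The coproduct of $Q_\la$ is $\sum_\eta Q_\eta\otimes Q_{\la/\eta}$. By (S5), the restriction of $D^\la$ to $\mathcal Y_m\otimes\mathcal Y_n$ has class $\sum_\eta[D^\eta]\boxtimes N_\eta$ in the real Grothendieck group, where $\Fr N_\eta$ is a positive multiple of $Q_{\la/\eta}$. The elements $x_1,\dots,x_m$ act through $\mathcal Y_m$, and $D^\eta[v]\ne0$ only for $\eta=\mu$. Hence $\Phi(t_{\la/\mu})$ is a positive multiple of $Q_{\la/\mu}$.

The coefficient of $y_1\cdots y_n$ in $\Phi(g)$ is $2^n\sum_wg(w)$, by (S5). For $g=t_{\la/\mu}$ this is $2^n$ times the number of standard shifted tableaux of shape $\la/\mu$. That is also the coefficient in $Q_{\la/\mu}$, so the multiple is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
By \eqref{eq:vev} and Lemma \ref{lem:frob}, the maps $\Phi$ and $g\mapsto g(\Gamma)$ agree on all products $t_{\la/\mu}*t_{\nu/\rho}$. By Lemma \ref{lem:span} they agree on $g_\Th$. Thus $Q_\Th=\Phi(g_\Th)$, which is Schur $Q$-positive by Proposition \ref{prop:cone}.
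\end{proof}

\section{Proofs of the inequalities}\label{sec:cor}

\subsection{Cell transfer and sorting}

Both corollaries come from one operation on height functions.

\begin{prop}\label{prop:fold}
Let $\varphi:\mathbb Z\to\mathbb Z$ satisfy $\varphi(0)=0$ and $|\varphi(d+1)-\varphi(d)|=1$ for all $d$. For a pair $(\la,\nu)$ of strict partitions, let $(\tilde\la,\tilde\nu)$ be the pair with the same occupation and with
\[
h_{\tilde\nu}-h_{\tilde\la}=\varphi(h_\nu-h_\la).
\]
Define $(\tilde\mu,\tilde\rho)$ from $(\mu,\rho)$ in the same way. Then
\[
Q_{\tilde\la/\tilde\mu}\,Q_{\tilde\nu/\tilde\rho}\gq Q_{\la/\mu}\,Q_{\nu/\rho}.
\]
\end{prop}

\begin{proof}
Read the values of $h_\nu-h_\la$ from left to right, and then those of $h_\rho-h_\mu$ from right to left. Both functions vanish far to the right, and they change only at single sites. We obtain a walk $d_0,\dots,d_m$ whose $j$th step $d_j-d_{j-1}$ is the sign of the $j$th point. The walk $\varphi(d_0),\dots,\varphi(d_m)$ again has steps $\pm1$. Its signs $\tilde\sigma$ are those of the new quadruple, which in particular exists.

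Let $\Th\sim\sigma$ have an arc joining the points $j<j'$. The points between them are matched among themselves, with opposite signs. Hence $d_j=d_{j'-1}$ and $d_{j-1}=d_{j'}$. These equalities persist after applying $\varphi$, so the arc joins opposite signs of $\tilde\sigma$.

Thus $\Th\sim\sigma$ implies $\Th\sim\tilde\sigma$. By Theorem \ref{thm:main}(i) the difference of the two products is a sum of functions $Q_\Th$, and part (iii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cell}]
Take $\varphi(d)=-|d|$. Then $h_{\tilde\la}=\max(h_\la,h_\nu)$ and $h_{\tilde\nu}=\min(h_\la,h_\nu)$, and likewise for the inner shapes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sort}]
For $k=2$ take $\varphi(d)=0$ for even $d$ and $\varphi(d)=-1$ for odd $d$. The new heights are the ceiling and the floor of $(h_\la+h_\nu)/2$, which are the heights of $\gamma^{[1]}$ and $\gamma^{[2]}$.

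For general $k$, apply this to two factors $j<j'$ as long as doing so changes something. Each step raises the product in the order $\gq$. Let $h_j$ denote the height function of the $j$th outer or inner shape, and form the sums $\sum h_j(s)^2$ and $\sum j\,h_j(s)$ over all $j$, all $s$ and both kinds of shapes. Each step either lowers the first sum, or preserves it and lowers the second. So the process stops.

At the end $0\le h_j-h_{j'}\le1$ for $j<j'$, while $\sum_jh_j$ has not changed. These conditions characterize the $\gamma^{[j]}$ and the $\delta^{[j]}$.
\end{proof}

\subsection{Pfaffinants}

\begin{proof}[Proof of Corollary \ref{cor:pf}]
By Schur's Pfaffian formula \cite[III.8]{Mac}, $\Pf A_I$ is the $Q$-function of $(\gamma_a)_{a\in I}$ if these numbers are distinct. Otherwise it is zero. If a value occurs three times in $\gamma$, all the products vanish. So we may assume that the positive entries of $\gamma$ define an occupation $\bb$.

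Let $\Th$ be a link pattern for the occupations $0$ and $\bb$. Transport it to the indices of the single entries of $\gamma$. Add an arc between the two indices of each repeated entry, and leave the index of a zero entry unmatched. The added arcs join neighbours, and a zero entry comes last, so the result is a link pattern $D(\Th)$ on $\{1,\dots,2n\}$.

Theorem \ref{thm:main}(i) gives $\Pf A_I\,\Pf A_{I^c}=\sum_{\Th:\,D(\Th)\sim I}Q_\Th$ for every even $I$. Therefore
\[
\sum_Ic_I\Pf A_I\,\Pf A_{I^c}=\sum_\Th\Big(\sum_{I:\ D(\Th)\sim I}c_I\Big)Q_\Th\gq0 .\qedhere
\]
\end{proof}

\subsection{Comparison of the two sides}

\begin{proof}[Proof of Corollary \ref{cor:det}]
(a) Suppose that $\Th\sim\sigma$ has an unmatched point, and let $s$ be the rightmost one. The points to its right are matched among themselves, so $h_\la(s+1)=h_\nu(s+1)$. Since $h_\la\ge h_\nu$, the sign of $s$ is $+$. Hence only patterns with $u(\Th)=0$ occur in Theorem \ref{thm:main}(ii). They form part of the sum in Theorem \ref{thm:main}(i).

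(b) Here the signs of all points, read from right to left, are $-,+,-,+,\dots$. Every arc encloses an even number of points, so every pattern is compatible. Its unmatched points also have the required alternating signs. Thus every pattern occurs with coefficient $1$ in (i), and with coefficient $2^{u(\Th)/2}\ge1$ in (ii).

(c) Apply (b) to the pair $(\nu,\la)$, transpose the partition, and apply (a) to the pair $(\la-1,\nu+1)$:
\[
Q_{\la-1}Q_{\nu+1}\gq2^\ell S_{(\la-1\,|\,\nu)}=2^\ell S_{(\nu\,|\,\la-1)}\gq Q_\la Q_\nu .\qedhere
\]
\end{proof}

\section{Summary}

Folding a charged fermion gives two families of expectation values: products of two skew Schur $Q$-functions, and the determinants $S_\kappa$. We expanded both in the functions $Q_\Th$ attached to link patterns, and proved that each $Q_\Th$ is Schur $Q$-positive. This settles the cell transfer and sorting conjectures of Lam and Pylyavskyy, the latter for any number of skew shapes. It settles their pfaffinant conjecture for non-skew shapes and supplies a version for skew shapes. The comparison of the two expansions also gives log-concavity for interlacing shapes.

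Two problems are not solved here. We have no tableau rule for the coefficients of $Q_\Th$ in the basis $Q_\la$, and we do not know whether the interlacing hypothesis in Corollary \ref{cor:det}(c) can be removed.

\begin{thebibliography}{99}
\bibitem{An} I.~I. Anguelova, \emph{Twisted vertex algebras, bicharacter construction and boson-fermion correspondences}, J. Math. Phys. 54 (2013), 121702.
\bibitem{BeK} A. Berenstein and D. Kazhdan, \emph{Geometric and unipotent crystals II: from unipotent bicrystals to crystal bases}, Contemp. Math. 433 (2007), 13--88.
\bibitem{BK} J. Brundan and A. Kleshchev, \emph{Hecke--Clifford superalgebras, crystals of type $A_{2\ell}^{(2)}$ and modular branching rules for $\widehat S_n$}, Represent. Theory 5 (2001), 317--403.
\bibitem{BS} J. Brundan and C. Stroppel, \emph{Highest weight categories arising from Khovanov's diagram algebra III: category $\mathcal O$}, Represent. Theory 15 (2011), 170--243.
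\bibitem{DJKM} E. Date, M. Jimbo, M. Kashiwara and T. Miwa, \emph{Transformation groups for soliton equations IV}, Physica D 4 (1982), 343--365.
\bibitem{Neg} \emph{Determinantal identities and negative coefficients in Schur and Schur $Q$ expansions}, preprint, arXiv:2612.36091.
\bibitem{FFLP} S. Fomin, W. Fulton, C.-K. Li and Y.-T. Poon, \emph{Eigenvalues, singular values, and Littlewood--Richardson coefficients}, Amer. J. Math. 127 (2005), 101--127.
\bibitem{Gu} M. Gurevich, \emph{Decomposition rules for the ring of representations of non-Archimedean $GL_n$}, Int. Math. Res. Not. (2020).
\bibitem{Ha} M. Haiman, \emph{Hecke algebra characters and immanant conjectures}, J. Amer. Math. Soc. 6 (1993), 569--595.
\bibitem{Hu} J.~E. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Springer, 1972.
\bibitem{Jo} T. J\'ozefiak, \emph{A class of projective representations of hyperoctahedral groups and Schur $Q$-functions}, Banach Center Publ. 26, Part 2 (1990), 317--326.
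\bibitem{JP} T. J\'ozefiak and P. Pragacz, \emph{A determinantal formula for skew $Q$-functions}, J. London Math. Soc. 43 (1991), 76--90.
\bibitem{Kl} A. Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge University Press, 2005.
\bibitem{LPP} T. Lam, A. Postnikov and P. Pylyavskyy, \emph{Schur positivity and Schur log-concavity}, Amer. J. Math. 129 (2007), 1611--1622.
\bibitem{LPmon} T. Lam and P. Pylyavskyy, \emph{Cell transfer and monomial positivity}, J. Algebraic Combin. 26 (2007), 209--224.
\bibitem{LPpeak} T. Lam and P. Pylyavskyy, \emph{$P$-partition products and fundamental quasi-symmetric function positivity}, Adv. in Appl. Math. 40 (2008), 271--294.
\bibitem{LP} T. Lam and P. Pylyavskyy, \emph{Temperley--Lieb pfaffinants and Schur $Q$-positivity conjectures}, Adv. Math. 218 (2008), 1654--1684.
\bibitem{Mac} I.~G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.
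\bibitem{Na} M. Nazarov, \emph{Young's symmetrizers for projective representations of the symmetric group}, Adv. Math. 127 (1997), 190--257.
\bibitem{NP} S. Nguyen and P. Pylyavskyy, \emph{Temperley--Lieb crystals}, arXiv:2402.18716.
\bibitem{Ok} A. Okounkov, \emph{Log-concavity of multiplicities with application to characters of $U(\infty)$}, Adv. Math. 127 (1997), 258--282.
\bibitem{RS} B. Rhoades and M. Skandera, \emph{Temperley--Lieb immanants}, Ann. Comb. 9 (2005), 451--494.
\bibitem{Se} A.~N. Sergeev, \emph{The tensor algebra of the identity representation as a module over the Lie superalgebras $GL(n,m)$ and $Q(n)$}, Math. USSR Sb. 51 (1985), 419--427.
\bibitem{St} J.~R. Stembridge, \emph{Shifted tableaux and the projective representations of symmetric groups}, Adv. Math. 74 (1989), 87--134.
\bibitem{WW} J. Wan and W. Wang, \emph{Lectures on spin representation theory of symmetric groups}, Bull. Inst. Math. Acad. Sin. (N.S.) 7 (2012), 91--164.
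\bibitem{You} Y. You, \emph{Polynomial solutions of the BKP hierarchy and projective representations of symmetric groups}, in: Infinite-dimensional Lie algebras and groups, World Scientific, 1989, 449--464.
\end{thebibliography}

\end{document}
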